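\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Pq}{\mathbf P}
\newcommand{\Eq}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\sC}{\mathsf C}
\newcommand{\sd}{\mathsf d}
\newcommand{\sm}{\mathsf m}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
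\title{Anomalous homogenization of a semilinear elliptic PDE with a compressible random drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an elliptic PDE in dimension $d\ge3$ whose singular drift is a weak Gaussian field with correlations of order $|x|^{-2+2\gamma}$. The field is neither a gradient nor divergence free. For $\gamma=0$ the equation homogenizes almost surely once the operator is divided by an explicit power of $|\log\eps|$. For small $\gamma>0$ it does not homogenize, and we compute the scaling exponent of the associated diffusion to first order in $\gamma$. Both exponents were predicted by physicists in the 1980s. The proof is probabilistic and renormalizes the resolvent of the diffusion scale by scale.
\end{abstract}

\section{Introduction}

Homogenization asks which equation is seen on large scales when the true coefficients vary on a very small one. If the operator generates a diffusion, this is a question about the long time behaviour of that diffusion. For periodic coefficients this point of view goes back to Freidlin \cite{Fre}, and Pardoux \cite{Par} applied it to semilinear equations. Hairer and Pardoux \cite{HP} in the linear case, and Pardoux and Sow \cite{PS} for the semilinear Dirichlet problem, showed that it works even when the second order part vanishes on an open set. These works do not require the drift of order $\eps^{-1}$ to be a gradient or divergence free, because the torus supplies an invariant measure and a corrector.

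In a random medium neither object is available for a general drift. For weak isotropic drifts with a finite range of dependence and $d\ge3$, the invariance principle is due to Bricmont and Kupiainen \cite{BK} on the lattice and to Sznitman and Zeitouni \cite{SZ} for diffusions. See also \cite{BZ,BB} for exit laws and Fehrman \cite{Feh} for the Dirichlet problem. According to Bouchaud, Comtet, Georges and Le Doussal \cite{BCGL} and Honkonen and Karjalainen \cite{HK} (see the review \cite{BG}), this picture ends when the correlations decay like $|x|^{-2}$. They predict logarithmic corrections at this threshold and anomalous exponents beyond it, both depending continuously on the compressibility of the drift.

To our knowledge these predictions have been proved only at the two ends of the family, where the operator has a divergence form. For divergence free drifts, after the planar results \cite{TV,CHT,CMOW}, Armstrong, Bou-Rabee and Kuusi obtained a superdiffusive invariance principle at the threshold \cite{ABK1} and power law superdiffusion slightly beyond it \cite{ABK2}. They treated gradient drifts at the threshold in \cite{ABK3}. Here we treat every intermediate compressibility, at weak disorder and for $d\ge3$.

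To be specific, let
\begin{equation}\label{Leps}
L_\eps=\Delta+\frac1\eps\,b\Big(\frac x\eps\Big)\cdot\nabla ,
\end{equation}
where $b$ is a small isotropic Gaussian field with correlations of order $|x|^{-2+2\gamma}$, whose gradient part carries a fraction $\vt\in(0,1)$ of the variance. Put
\begin{equation}\label{beta}
\beta=\frac{1-2\vt}{2(1-\vt)}\in\Big(-\infty,\frac12\Big).
\end{equation}
For $\gamma=0$ we show that, in a smooth bounded domain $G$, the problem
\begin{equation}\label{pde}
\left\{
\begin{aligned}
|\log\eps|^{-\beta}L_\eps u^\eps(x)+f(x,u^\eps(x))&=0,&&x\in G,\\
u^\eps(x)&=g(x),&&x\in\partial G,
\end{aligned}\right.
\end{equation}
homogenizes almost surely. The underlying diffusion satisfies a quenched invariance principle on the scale $|X_t|^2\approx t(\log t)^\beta$. For small $\gamma>0$ we show that no normalization of $L_\eps$ homogenizes, and that the diffusion needs a time $r^{2-2\beta\gamma+O(\gamma^{5/4})}$ to travel a distance $r$. It is therefore superdiffusive if $\vt<1/2$ and subdiffusive if $\vt>1/2$. For $\gamma>0$ we do not prove that an exact exponent or a scaling limit exists. Unlike \cite{PS}, we keep the second order part constant and let $f$ depend on $(x,u)$ only.

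As in \cite{BK,SZ}, the proof combines perturbation theory with a separate control of traps, and as in \cite{BZ,BB} the coarse grained kernel is replaced by the Brownian one at bad points. The new difficulty is that the small scales change the response of the particle to the large scale drift, and this response has to be followed through infinitely many scales. We never differentiate a quenched quantity with respect to the drift. We read the response off the first Wiener chaos of a bounded local variable, where the Cameron--Martin formula controls it. That the first chaos dominates at long distance is the principle behind \cite{DM}. We also borrow the slicing of propagators from constructive field theory \cite{Riv}, and Lipschitz surfaces of open sites from \cite{DDGHS}.

Section 2 describes the medium and defines the renormalized coefficients. Section 3 states and proves the main theorems, using four propositions whose proofs are given in Section 4.

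\section{Diffusions with a Gaussian drift}

The symbols $\PP$, $\EE$ and $\|\cdot\|_p$ refer to the medium. Given $b$, let $\Pq_x$ be the law of the solution of
\[
X_t=x+\int_0^tb(X_s)\,ds+\sqrt2\,B_t ,
\]
where $B$ is a standard Brownian motion. Then $\eps X_{t/\eps^2}$ has generator $L_\eps$. We write $\|\cdot\|$ for the total variation norm, $\square(y,r)=\{x:|x-y|_\infty\le r\}$, and
\[
[\varphi]_r=\max_{0\le i\le d+3}r^i\sup|\nabla^i\varphi| .
\]
A number is \emph{dyadic} if it belongs to $2^{\Z}$.

\subsection{Assumptions and preliminary results}

Our assumption \textbf{(H1)} has three parts.

\medskip\noindent\textbf{(H1.1)} $d\ge3$, $0<\vt<1$, and $\zeta$ is the centered Gaussian generalized vector field with covariance
\[
\sC(x)=\frac d{|S^{d-1}|}\int_{\R^d}e^{iq\cdot x}|q|^{2-d-2\gamma}\Big(\vt\,\Pi_q+\frac{1-\vt}{d-1}(I-\Pi_q)\Big)dq,\qquad \Pi_q=\frac{q\otimes q}{|q|^2}.
\]
\textbf{(H1.2)} $b=\lambda\,\chi*\zeta$, where $\chi$ is a smooth radial probability density supported in the unit ball.

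\medskip\noindent\textbf{(H1.3)} $0<\lambda\le\lambda_0$ and $0\le\gamma\le\lambda_0$, where $\lambda_0=\lambda_0(d,\vt,\chi)>0$ is small enough.

\medskip
The field $b$ is smooth and grows sublinearly, so $X$ does not explode. The law of $\zeta$ is invariant under isometries and under $\zeta\mapsto r^{1-\gamma}\zeta(r\,\cdot)$. Unless stated otherwise, constants $c,C$ may depend on $d,\vt,\chi$ and on fixed exponents, but not on $\lambda$, $\gamma$ or the scale.

We split $\zeta$ into scales. For suitable $c_1\ge c$ and $0\le c_2,c_3\le C$, the smooth covariance $\mathsf c$ with spectral density
\[
\hat\chi(q/2)^2\big(c_1I+c_2\,q\otimes q+c_3(|q|^2I-q\otimes q)\big)
\]
is supported in the unit ball and satisfies $\sC(x)=\int_0^\infty t^{2\gamma-2}\mathsf c(x/t)\,dt/t$. We may thus write $\zeta=\zeta^{<t}+\zeta^{>t}$, with independent increments in $t$. The field $\zeta^{<t}$ has range of dependence $t$, and $\|\nabla^i\zeta^{>t}(x)\|_2\le C_it^{\gamma-1-i}$. Let $\cG_t=\sigma(\zeta^{>t'},t'\ge t)$. The spectral density of $\zeta^{<1}$ is at least $c(1+|q|)^{-2d}I$. Hence the Cameron--Martin norms of $\zeta^{<1}$ and of $\zeta$ are bounded by a constant times the $H^d(\R^d)$ norm.

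A random variable $F$ is \emph{local in $U$} if it depends only on the restriction of $\zeta$ to $U$. For bounded $U$ and $v\in\R^d$ we set
\[
\EE^vF=\EE F(\zeta+v),\qquad \partial F=\nabla_v\EE^vF\big|_{v=0}.
\]
If $U$ is a union of at most three balls of radius $s$, the shift by $v$ is realized on $U$ by a function of Cameron--Martin norm at most $Cs^{1-\gamma}|v|$. The Cameron--Martin formula then gives
\begin{equation}\label{CM}
|\nabla_v^j\EE^vF|\le C_j\,s^{j(1-\gamma)}(\EE^vF^2)^{1/2}.
\end{equation}

\begin{lemma}\label{cond}
Let $F$ be centered and local in such a set $U$. For $t\ge s$ and $p\ge2$,
\[
\|\EE[F|\cG_t]\|_p\le C_p(s/t)^{1-\gamma}\|F\|_p .
\]
If $U$ is one ball and $\partial F=0$, the exponent $1-\gamma$ can be doubled.
\end{lemma}

\begin{proof}
By scaling, $s=1$. For a test function $\phi$ supported in $U$ we have $\EE[\zeta(\phi)|\cG_t]=\langle\phi,\zeta^{>t}\rangle$. After multiplication by a cutoff equal to $1$ on $U$, the Cameron--Martin norm of $\zeta^{>t}$ is $O(t^{\gamma-1})$ in $L^2(\PP)$. So the conditional expectation has norm $a\le Ct^{\gamma-1}$ on the Gaussian space generated in $U$. By hypercontractivity \cite[Chapters 4 and 5]{Jan}, it maps the $n$-th chaos of this space into $L^p$ with norm at most $(a\sqrt{p-1})^n$. We sum over $n$ if $a\sqrt{p-1}\le1/2$, and use Jensen's inequality otherwise. If $\partial F=0$, the first chaos component of $F$ annihilates constants. We may then subtract from $\zeta^{>t}$ its value at the center of $U$, which gains a factor $t^{-1}$.
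\end{proof}

\begin{corollary}\label{sum}
Let $t\ge s$ and, for $z\in s\Z^d\cap B(0,t)$, let $F_z$ be centered and local in $B(z,as)$. Then
\[
\Big\|\sum_zF_z\Big\|_p\le C_{p,a}(t/s)^{d-\kappa}\max_z\|F_z\|_p
\]
with $\kappa=1-\gamma$. If $\partial F_z=0$ for all $z$, one can take $\kappa=5/4$.
\end{corollary}

\begin{proof}
Take $s=1$. Write $F_z$ as the sum of $F_z-\EE[F_z|\cG_1]$, of the differences $\EE[F_z|\cG_{2^i}]-\EE[F_z|\cG_{2^{i+1}}]$ for $1\le2^i<t$, and of a last conditional expectation, which Lemma \ref{cond} bounds directly. Given $\cG_{2^{i+1}}$, the $i$-th differences are centered and have range of dependence $C2^i$. Group them in cubes of that size. By the Marcinkiewicz--Zygmund inequality their sum has norm at most $C2^{(d-\kappa)i}(t/2^i)^{d/2}\max\|F_z\|_p$. The first terms are treated like $i=0$. We conclude because $\kappa<d/2$.
\end{proof}

A \emph{block} is a cube of one of the standard dyadic partitions of a lattice $r\Z^d$. We write $|\Lambda|$ for the number of sites on one side of the block $\Lambda$.

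\begin{lemma}\label{mark}
For $z\in r\Z^d$ let $E_z$ be an event local in $B(z,ar)$, of probability at most $p\le p(a)$. One can mark blocks, depending on the medium, so that every $z$ for which $E_z$ occurs lies in a marked block and, for distinct blocks,
\begin{equation}\label{marks}
\PP(\Lambda_1,\dots,\Lambda_l\text{ are marked})\le p^{\,c(a)\sum_i|\Lambda_i|}.
\end{equation}
\end{lemma}

\begin{proof}
Take $r=1$ and $K^2=c'\log(1/p)$ with $c'$ small. For $i\ge1$, mark a block of side $2^i$ if the $C^d$ norm of $\zeta^{>2^{i-1}}-\zeta^{>2^i}$ on its $2a$-neighbourhood exceeds $K2^{-i/4}$. By Gaussian concentration this has probability at most $C\exp(-cK^22^i)$. Mark the block $\{z\}$ if $E_z$ occurs and no larger marked block contains $z$. In that case the $C^d$ norm of $\zeta^{>1}$ on $B(z,2a)$ is at most $6K$.

Let $\pi(w)=\PP(E_z|\zeta^{>1}=w)$. If $w$ and $w'$ obey the last bound, the Cameron--Martin formula for $\zeta^{<1}$ gives $\pi(w)\le e^{CK^2}\pi(w')^{1/2}$. The bound holds with probability at least $1/2$, so we can choose $w'$ with $\pi(w')\le2p$. Hence $\pi(w)\le p^{1/4}$.

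From the given blocks of each size, extract a fixed fraction of well separated ones. The marks of those of size at least $2$ are independent and $\cG_1$-measurable. The marks of the single sites are independent given $\cG_1$. This proves \eqref{marks}.
\end{proof}

\subsection{The resolvent equation}

For $k\in\Z$ we define a diffusivity $D_k$ and a disorder strength $\delta_k$ at the scale $2^k$. Given these, put
\[
T_k=T(2^k)=4^k/D_k,\qquad \rho_k=\log^2\delta_k .
\]
With $\mathbf e$ an independent exponential variable of mean one, let
\[
P_k\varphi(x)=\Eq_x\varphi(X_{T_k\mathbf e}),\qquad Q_k=(1-4^k\Delta)^{-1}.
\]
Let $Y_k$ be the position at time $T_k\mathbf e$ of the process stopped on leaving $B(X_0,\rho_k2^k)$, and let $P_k^\circ(x,\cdot)$ be its law under $\Pq_x$.

Let $k_0$ be the first $k\ge0$ with $2^k\ge(\lambda2^{\gamma k})^{-10}$. For $k\le k_0$ we set $D_k=1$ and $\delta_k=\lambda2^{\gamma\max(k,0)}$. For $k\ge k_0$ we set
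\begin{equation}\label{defD}
D_{k+1}=\frac{\EE\Eq_0|Y_k|^2}{2dT_k},\qquad m_{k+1}I=\frac{\partial(\Eq_0Y_k)}{T_k},\qquad \delta_{k+1}=\frac{2^{(k+1)\gamma}m_{k+1}}{D_{k+1}}.
\end{equation}
The mobility $m_{k+1}$ is a scalar by isotropy. Its positivity will be part of the induction.

\begin{definition}
A point $x$ is $k$-good if
\begin{itemize}
\item[\rm(a)] $|P_k^\circ\varphi(x)-Q_k\varphi(x)|\le\delta_k^{9/10}[\varphi]_{2^k}$ for all $\varphi$;
\item[\rm(b)] $\|P_k^\circ(x,\cdot)-P_k^\circ(y,\cdot)\|\le\delta_k^{1/20}$ whenever $|x-y|\le\delta_k2^k$.
\end{itemize}
\end{definition}

We shall choose a large exponent $\nu$, then a small $\delta_*$, and finally $\lambda_0\le\delta_*^3$. The induction hypothesis $(\cH_k)$ consists of
\begin{gather}
\PP\big(\text{all points of }\square(0,2^k)\text{ are $k$-good}\big)\ge1-\delta_k^\nu,\label{Hp}\\
0<\delta_{k+1}\le\delta_*,\qquad \Big|\log\frac{\delta_{k+1}}{\delta_k}\Big|\le\delta_*^{1/2},\qquad \Big|\log\frac{D_{k+1}}{D_k}\Big|\le\delta_k^{0.95}.\label{Hd}
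\end{gather}
It implies $2^{1.9}\le T_{k+1}/T_k\le2^{2.1}$. We write $O(\delta^\infty)$ for a quantity which is $O(\delta^n)$ for every $n$.

Stop $X$ and $x+\sqrt2B$ on leaving a set $U$ or at an independent time of mean $T$. By Girsanov's theorem and Pinsker's inequality, their laws differ in total variation by at most
\begin{equation}\label{gir}
C\sqrt T\,\sup_U|b|.
\end{equation}
On a ball of radius $\delta_k^{-C}$ we have $|b|\le\lambda\rho_k$ with probability $1-O(\delta_k^\infty)$. Hence $(\cH_k)$ holds for $k\le0$. For the same reason, if $k\le k_0$ and $2^k\le\delta_k^{-1/5}$, then (b) holds on $\square(0,2^k)$ with probability $1-O(\delta_k^\infty)$. Clearly \eqref{Hd} holds for all $k<k_0$.

\begin{lemma}\label{weak}
Suppose that {\rm(a)} holds on $B(x,2\rho_k2^k)$, either as stated or with $P_k$ in place of $P_k^\circ$. Then the Prokhorov distance between the law of $2^{-k}(X_{T_k\cdot}-x)$ under $\Pq_x$ and the law of $\sqrt2B$ tends to $0$ with $\delta_k$, uniformly in $k$, $x$ and $b$. Moreover, the process leaves $B(x,\rho_k2^k)$ before $T_k\mathbf e$ with probability $O(\delta_k^\infty)$.
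\end{lemma}

\begin{proof}
Use $2^k$ and $T_k$ as units. Testing (a) with a cutoff shows that the stopping has probability $O(\delta_k^{9/10})$. So in both cases (a) holds for $P_k$, up to a constant. For $\psi\in C_c^\infty$ put $\varphi=(1-\Delta)\psi$ and $u=P_k\varphi$. Then $u(X_t)-\int_0^t(u-\varphi)(X_s)ds$ is a martingale. As $\delta_k\to0$, we have $u\to\psi$ and $u-\varphi\to\Delta\psi$, boundedly and locally uniformly. Choosing bump functions, we find that the probability of moving by $a$ within time $t$ is at most $Ct/a^2+o(1)$, locally uniformly in the starting point. Aldous' criterion gives tightness, and every limit solves the martingale problem for $\Delta$.

The same argument applies to all starting points $y\in B(x,\rho_k)$. So the process started from $y$ leaves $B(y,1)$ before $\mathbf e$ with probability at most $1-c$. The strong Markov property gives the bound $Ce^{-c\rho_k}$.
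\end{proof}

\section{Homogenization of an elliptic PDE and its failure}

For \eqref{pde} we make the following assumption \textbf{(H2)}.

\medskip\noindent\textbf{(H2.1)} $G$ is bounded with a $C^2$ boundary, and $g\in C(\partial G)$.

\medskip\noindent\textbf{(H2.2)} $f\in C(\overline G\times\R)$, and there are $0<K_1\le K_2$ such that
\[
-K_2\le\frac{f(x,y)-f(x,y')}{y-y'}\le-K_1\qquad(x\in\overline G,\ y\ne y').
\]

Our two main results follow. Recall the exponent $\beta$ from \eqref{beta}.

\begin{theorem}\label{crit}
Assume {\rm(H1)} with $\gamma=0$. There is a constant $A\in(0,\infty)$, depending on $d,\vt,\chi,\lambda$, such that the following holds $\PP$-almost surely.

{\rm(i)} If $x_\eps\to x$, the diffusion with generator $|\log\eps|^{-\beta}L_\eps$ started from $x_\eps$ converges in law to $x+\sqrt{2A}\,B$.

{\rm(ii)} Under {\rm(H2)}, the solution of \eqref{pde} converges uniformly on $\overline G$ to the solution of
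\[
A\Delta u+f(x,u)=0\ \text{ in }G,\qquad u=g\ \text{ on }\partial G .
\]
\end{theorem}

\begin{theorem}\label{super}
Assume {\rm(H1)} with $\gamma>0$, and let $\tau_r$ be the exit time of $X$ from $B(0,r)$.

{\rm(i)} For $\PP$-almost every $b$, and $\Pq_0$-almost surely, all limit points as $r\to\infty$ of
\[
\frac{\log\tau_r}{\log r}\qquad\text{and of}\qquad\frac{\log\Eq_0\tau_r}{\log r}
\]
lie within $C\gamma^{5/4}$ of $2-2\beta\gamma$.

{\rm(ii)} Let $L_\eps u^\eps=0$ in the unit ball, with $u^\eps=x_1$ on its boundary. Then
\[
\liminf_{\eps\to0}\big\|\sup\nolimits_x|u^\eps(x)-x_1|\big\|_2\ge\frac{c\sqrt\gamma}{\log^4\gamma}.
\]
\end{theorem}

The function $u^\eps$ in (ii) is unchanged when $L_\eps$ is multiplied by a constant. Thus no normalization of $L_\eps$ homogenizes to a constant second order operator, even along a subsequence.

Traps will be controlled by the next result, which is proved in Section 4.

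\begin{proposition}\label{trap}
Let $M>0$, let $\delta_*$ be small depending on $M$, and assume $(\cH_j)$ for $j<k$. Let $r\le2^k$, $n\ge16$ and $R\ge4$ be dyadic.

{\rm(i)} If $\tau$ is the exit time from $\square(0,r)$, then $\PP(\sup_x\Eq_x\tau>tT(r))\le C_Mt^{-M}$ for $t\ge1$.

{\rm(ii)} With probability at least $1-e^{-n}$ there is a closed set $\Sigma\subset\{2r\le|x|_\infty\le3r\}$ which meets every path crossing this annulus and has the following property. From each point of $\Sigma$, with probability at least $c$, the process moves by at most $r/4$ in the norm $|\cdot|_\infty$ during the time $T(r/n)$.

{\rm(iii)} Let $L=2^k/R$. With probability at least $1-C_MR^{-M}$, the expected time spent in $\square(0,L)$ before $T_k\mathbf e$ is at most $R^{1/2}T(L)$, for every starting point.
\end{proposition}

\subsection{The renormalization property}

Fix $k\ge1$, assume $(\cH_j)$ for $j<k$, and write $\delta=\delta_k$, $\rho=\rho_k$. We write $F\prec a$, or $F=O_\prec(a)$, if for all $\kappa>0$ and $p<\infty$ we have $\|F\|_p\le\delta^{-\kappa}a$ once $\delta_*$ is small enough, uniformly in $k$, $\lambda$ and $\gamma$. Such bounds can be multiplied, pass to the maximum of $\delta^{-C}$ variables, and give $\PP(|F|>\delta^{-\kappa}a)\le\delta^{2\nu}$. Only finitely many pairs $(\kappa,p)$ are used in the end. We have $\rho\prec1$ and $\delta^{-\gamma}\prec1$. By \eqref{Hd},
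\begin{equation}\label{slow}
\delta\prec\delta_j\prec\delta,\qquad D_j/D_k-1\prec\delta^{0.95}\qquad\text{if }\delta^C\le2^{j-k}\le1 .
\end{equation}

We compare the scale $2^k$ with a dyadic scale $L=2^k/R$ in three cases.
\begin{itemize}
\item[] \textbf{Case 1:} $k\le k_0$ and $L=1$. We put $\eta=\delta^{0.97}$.
\item[] \textbf{Case 2:} $k>k_0$ and $\delta^{-10}\le R<2\delta^{-10}$. We put $\eta=\delta^{8/9}$.
\item[] \textbf{Case 3:} $2^k>\delta^{-1/5}$ and $\frac12\delta^{-1/5}<R\le\delta^{-1/5}$. We put $\eta=\delta^{8/9}$.
\end{itemize}
Since $2^j\delta_j^{10}$ increases with $j$, we always have $L\ge1$ and $R\le4\delta^{-10}$.

In this subsection and in Sections 4.2--4.4 we take $L$ and $T(L)$ as units of length and time. We replace $\zeta$ by $L^{1-\gamma}\zeta(L\,\cdot)$, which has the same law. We denote by $D$, $P$, $P^\circ$ and $Q=(1-\Delta)^{-1}$ the objects attached to the scale $L$, and by $Q^\circ$ the analogue of $P^\circ$ for $\sqrt2B$. Put $\mathcal O=B(0,\delta^{-40})$.

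Let $I_r$ be convolution with $r^{-d}\chi(\cdot/r)$, and let $h\le\delta^{1001}$ be a dyadic number comparable to a fixed large power of $\delta$. Define
\[
S(x,\cdot)=\begin{cases}(P^\circ-Q^\circ)I_h(x,\cdot)&\text{if this measure has norm at most }\eta,\\0&\text{otherwise.}\end{cases}
\]
Then $S1=0$, the measure $S(x,\cdot)$ is supported and local in $B(x,3\rho)$, and the law of $S$ is invariant under isometries. Its drift $\xi(x)=\int S(x,dy)(y-x)$ is centered. We define two numbers by
\[
\partial\xi(0)=\alpha I,\qquad \sigma=\frac1{2d}\,\EE\int S(0,dy)|y|^2 .
\]
By \eqref{CM}, $\alpha,\sigma\prec\eta$. The next three propositions are proved in Section 4.

\begin{proposition}\label{base}
With probability $1-O(\delta^\infty)$ there is a set $\cB$, covered by $\rho^C$ unit cubes, such that

{\rm(i)} $P(x,\R^d\setminus B(x,C\rho^2))=O(\delta^\infty)$ for all $x\in\mathcal O$;

{\rm(ii)} for $x\in2\mathcal O\setminus\cB$ and $|x-y|\le h$,
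\[
\|P(x,\cdot)-P(y,\cdot)\|+\|(PI_h-Q-S)(x,\cdot)\|\le\delta^{1000}.
\]
The set $\cB$ is empty with probability at least $1-\delta^{\nu/8}$, and with probability $1-O(\delta^\infty)$ in Case 1.
\end{proposition}

For $\mu\le1/2$ with $1/2\le\mu R^2\le8$, put $\Gamma=(\mu-\Delta)^{-1}$ and
\[
\cV=(1-(1-\mu)Q)^{-1}=I+(1-\mu)\Gamma,\qquad V=(1-\mu)\cV .
\]
Note that $\mu\cV$ is convolution with an even probability measure. Given $\varphi$, let $w_0=\mu\cV\varphi$ and $w_n=(VS)^nw_0$.

\begin{proposition}\label{exp}
For $1\le n\le40$, with suprema over $x,y\in2\mathcal O$ and $[\varphi]_R\le1$,
\[
\sup|w_n(x)|\prec\eta^n,\qquad \sup\frac{|w_n(x)-w_n(y)|}{1+|x-y|}\prec\frac1R,\qquad \sup|w_1(x)|\prec|\alpha|+|\sigma|+R^{-1/4}.
\]
The first bound remains true if each factor $V$ is replaced by $I$ or by $\Gamma$.
\end{proposition}

The contributions of order $n$ to the diffusivity and to the mobility are
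\[
\sd_n(\mu)=\frac1{2d}\,\EE\big[(SV)^{n-1}S|x|^2\big](0),\qquad \sm_n(\mu)I=\partial\big[(SV)^{n-1}\xi(0)\big].
\]
They satisfy
\begin{equation}\label{dm}
\sd_n,\ \sm_n\prec\eta^n .
\end{equation}
Indeed, $\EE[(SV)^{n-1}S]$ is convolution with an even measure of mass zero, so it maps $|x|^2$ to a constant. Also $\zeta+v$ is stationary. We may therefore insert $\mu\cV$ on the left in both definitions. Truncating $\Gamma$ at distance $\rho R$ costs $O(\delta^\infty)$. Now apply Proposition \ref{exp} to $|x|^2$ and $x$, cut off outside $B(0,\rho^2R)$. The resulting variables are $O_\prec(\eta^n)$ and $O_\prec(\eta^n/R)$, and by \eqref{CM} the derivative $\partial$ costs a factor $C\rho R$.

\begin{proposition}\label{loop}
In Case 2, for two admissible values $\mu<\mu'$, put
\[
\mathcal I=\int_0^\infty\Big(\frac1{\mu+q^2}-\frac1{\mu'+q^2}\Big)q^{1-2\gamma}dq .
\]
Then, up to errors $O_\prec(R^{-1/2})$,
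\begin{gather*}
\sd_2(\mu)-\sd_2(\mu')=\big(1-2(1-\gamma)\vt\big)\alpha^2\mathcal I,\\
\sm_2(\mu)-\sm_2(\mu')=0,\qquad \sm_3(\mu)-\sm_3(\mu')=-(1-\gamma)\vt\,\alpha^3\mathcal I .
\end{gather*}
\end{proposition}

Theorems \ref{crit} and \ref{super} will be deduced from the following statement.

\begin{theorem}\label{RG}
Under {\rm(H1)}, $(\cH_k)$ holds for every $k$. For $k>k_0$,
\begin{align}
\log_2\frac{D_{k+1}}{D_k}&=(1-2\vt)\delta_k^2+O(\delta_k^{5/2}+\gamma\delta_k^2),\label{flowD}\\
\log_2\frac{\delta_{k+1}}{\delta_k}&=\gamma-(1-\vt)\delta_k^2+O(\delta_k^{5/2}+\gamma\delta_k^2).\label{flowd}
\end{align}
\end{theorem}

\begin{proof}
We argue by induction, in the setting above. Let $\mu=T(L)/T_k$. By \eqref{slow}, $\mu R^2-1\prec\delta^{0.95}$.

\medskip\noindent{\sc Step 1 : a comparison principle.}
A geometric sum of exponential variables is exponential, so
\begin{equation}\label{res}
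U\varphi:=\mu\sum_{n\ge0}(1-\mu)^nP^n\varphi=\mu\varphi+(1-\mu)P_k\varphi,\qquad UP=P_k .
\end{equation}
We work on the event of Proposition \ref{base}. In Case 1 we also require $\cB=\emptyset$. In the other cases we require the conclusion of Proposition \ref{trap} (iii) for all cubes $\square(z,1)$ with $z\in\Z^d\cap2\mathcal O$. For $M$ large, all this has probability at least $1-\delta^{2\nu}$.

Call $x$ \emph{clean} if $\dist(x,\cB)\ge\rho^3$. Let $w,\varphi$ be bounded by $\delta^{-900}$ and put $\varrho=w-(1-\mu)Pw-\mu\varphi$. Suppose that $|\varrho|\le a_1$ at the clean points of $\mathcal O$ and $|\varrho|\le a_2$ on $\mathcal O$. We claim that
\begin{equation}\label{comp}
|w-U\varphi|\le a_1/\mu+\rho^CR^{1/2}a_2\mathbf 1_{\{\cB\ne\emptyset\}}+O(\delta^\infty)\quad\text{on }B(0,\delta^{-20}).
\end{equation}
Indeed, $w-U\varphi=\sum_n(1-\mu)^nP^n\varrho$. The terms $n>\delta^{-30}$ contribute $O(\delta^\infty)$. By Proposition \ref{base} (i), the chain with kernel $P$ leaves $\mathcal O$ in the first $\delta^{-30}$ steps with probability $O(\delta^\infty)$. The points which are not clean lie in $\rho^C$ cubes $\square=\square(z,1)$. For each of them $\sum_n(1-\mu)^nP^n\mathbf 1_\square$ is at most $1$ plus the expected time spent in $\square$ before $\mathbf e/\mu$, hence at most $1+R^{1/2}$.

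\medskip\noindent{\sc Step 2 : expansion of the resolvent in Cases 1 and 2.}
Let $[\varphi]_R\le1$ and $w=\sum_{n=0}^{40}w_n$. Then $|w|\le\delta^{-900}$ everywhere and
\[
w-(1-\mu)(Q+S)w-\mu\varphi=-(1-\mu)Sw_{40}.
\]
By Proposition \ref{exp}, outside an event of probability $C\delta^{2\nu}$, the right side is at most $\delta^{30}$ on $\frac32\mathcal O$ for all such $\varphi$.

Let $x\in\mathcal O$ be clean. Proposition \ref{base} (ii) gives $w=\mu\varphi+(1-\mu)PI_hw+O(\delta^{30})$ on $B(x,\rho^3)$. By the same proposition the right side oscillates by $O(\delta^{30})$ on balls of radius $h$. So $I_hw=w+O(\delta^{30})$ on $B(x,\rho^3-1)$, and hence $\varrho(x)=O(\delta^{30})$. On all of $\mathcal O$ we have $\varrho\prec1/R$, by Propositions \ref{base} (i) and \ref{exp}. Thus \eqref{res} and \eqref{comp} give, with probability at least $1-C\delta^{2\nu}$,
\begin{equation}\label{expan}
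\Big|P_k\varphi-\mu\Gamma\varphi-\frac1{1-\mu}\sum_{n=1}^{40}w_n\Big|\le\delta^9+\delta^4\mathbf 1_{\{\cB\ne\emptyset\}}\quad\text{on }B(0,\delta^{-20}),
\end{equation}
simultaneously for all $\varphi$ with $[\varphi]_R\le1$. In Case 2, when $\cB=\emptyset$, the same proof applies to $P_{k-1}$ and $\mu'=T(L)/T_{k-1}$.

Let $j=k$, or $j=k-1$ in Case 2, and suppose that $j\ge k_0$ and that \eqref{Hp} is known for $j$. Apply \eqref{expan} for $P_j$ to $|x|^2$ and $x$, cut off outside $B(0,\rho^2R)$. Outside an event of probability $\delta^{\nu/10}$, we have $\cB=\emptyset$ and, by Lemma \ref{weak}, $\|P_j(0,\cdot)-P_j^\circ(0,\cdot)\|=O(\delta^\infty)$. All terms are bounded by $\delta^{-1000}$, so for $\nu$ large this event is negligible in $L^2$. Arguing as for \eqref{dm}, we obtain, with $\mu_j=T(L)/T_j$,
\begin{equation}\label{obs}
\frac{D_{j+1}}D=1+\sum_{n=1}^{40}\sd_n(\mu_j)+O_\prec(\delta^9),\qquad \frac{L^\gamma m_{j+1}}D=\sum_{n=1}^{40}\sm_n(\mu_j)+O_\prec(\delta^9).
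\end{equation}
The factors $1/D$ and $L^\gamma/D$ come from the change of units. Note that $\sd_1=\sigma$ and $\sm_1=\alpha$ do not depend on $\mu$.

\medskip\noindent{\sc Step 3 : proof of \eqref{Hp}.}
In Case 2 we can use \eqref{obs} with $j=k-1$. With \eqref{defD}, \eqref{slow} and \eqref{dm}, it gives
\begin{equation}\label{alpha}
\sigma\prec\delta^{0.95},\qquad \alpha R^\gamma=\delta\big(1+O(\delta^{3/4})\big).
\end{equation}
So Proposition \ref{exp} yields $\sum_{n\ge1}|w_n|\prec\delta^{0.95}$. In Case 1 the same bound holds because $\eta=\delta^{0.97}$. Moreover $\mu\Gamma\varphi-Q_k\varphi\prec\delta^{0.95}$. By \eqref{expan}, with probability at least $1-C\delta^{2\nu}$,
\[
|P_k\varphi-Q_k\varphi|\le\delta^{0.92}[\varphi]_R\quad\text{on }B(0,\delta^{-20}).
\]
By Lemma \ref{weak}, $P_k$ and $P_k^\circ$ then differ by $O(\delta^\infty)$ on $\square(0,2R)$. This proves (a).

We already know (b) if $2^k\le\delta^{-1/5}$. Otherwise we use Case 3. Let $|\psi|\le1$, $\varphi=P\psi$ and
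\[
w=\mu\cV\varphi=\mu\varphi+(1-\mu)\mu\Gamma\varphi .
\]
Then $U\varphi=P_k\psi$, $\varrho=(1-\mu)(Q-P)w$, and $|w(x)-w(y)|\le2\mu+C|x-y|/R$. So we can take $a_2=C\rho^2/R$. Near a clean point $w=I_hw+O(\delta^{1000})$ by Proposition \ref{base} (ii), so we can take $a_1=C\eta$. By \eqref{comp}, $|P_k\psi-w|\le\delta^{1/15}$. Hence $|P_k\psi(x)-P_k\psi(y)|\le3\delta^{1/15}$ for $x\in\square(0,R)$ and $|x-y|\le\delta R$. This proves (b), and with it \eqref{Hp}.

\medskip\noindent{\sc Step 4 : the scale $k=k_0$.}
We use Case 1, where $\lambda\le\delta\prec\lambda$. With probability $1-O(\delta^\infty)$, $\xi(0)=\Eq_0\int_0^{\mathbf e\wedge\tau}b(X_t)dt$, where $\tau$ is the exit time from $B(0,\rho_0)$. By \eqref{gir}, replacing $X$ by $\sqrt2B$ changes this by $O_\prec(\lambda^2)$. The resulting expression is linear in $\zeta$, and \eqref{CM} gives $\alpha=\lambda+O_\prec(\lambda^2)$. By \eqref{obs}, $D_{k+1}=1+O_\prec(\delta^{0.97})$ and $m_{k+1}=\lambda(1+O_\prec(\delta^{0.94}))$. This proves \eqref{Hd}.

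\medskip\noindent{\sc Step 5 : the scales $k>k_0$.}
In Case 2, $\mu'/\mu=4+O_\prec(\delta^{0.95})$, so
\[
\mathcal I=R^{2\gamma}\log2\,\big(1+O(\gamma+\delta^{0.9})\big).
\]
Subtract the formulas \eqref{obs} for $j=k$ and $j=k-1$. The terms $n=1$ cancel. By \eqref{dm}, the terms $\sd_n$ with $n\ge3$ are $O_\prec(\delta^{24/9})$, and the terms $\sm_n/\alpha$ with $n\ge4$ are $O_\prec(\delta^{23/9})$. Both are $O(\delta^{5/2})$. Proposition \ref{loop} and \eqref{alpha} now give \eqref{flowD} and
\[
\log_2(m_{k+1}/m_k)=-\vt\delta^2+O(\delta^{5/2}+\gamma\delta^2).
\]
With \eqref{defD} this is \eqref{flowd}. Since $\gamma\le\delta_*^3$, the right side of \eqref{flowd} is negative when $\delta_k\ge\delta_*/2$. So \eqref{Hd} holds and the induction is complete.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{crit}]
In this proof constants may depend on $\lambda$. By \eqref{flowd},
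\[
\delta_{k+1}^{-2}-\delta_k^{-2}=2(1-\vt)\log2+O(\delta_k^{1/2}).
\]
Hence $\delta_k^2=(2(1-\vt)k\log2)^{-1}+O(k^{-5/4})$. By \eqref{flowD}, $\log(D_{k+1}/D_k)=\beta/k+O(k^{-5/4})$. So $D_k/(k\log2)^\beta$ has a limit $A\in(0,\infty)$.

For $\nu$ large, $\sum_kk^d\delta_k^\nu<\infty$. Almost surely, all points of $B(0,k2^k)$ are therefore $k$-good for all large $k$. Lemma \ref{weak} gives (i) along $\eps=2^{-k}$. For $2^{-k-1}<\eps\le2^{-k}$ we rescale by the bounded factor $\eps2^k$, which preserves the limit law. This proves (i).

Let $X^\eps$ be the diffusion in (i) and $\tau$ its exit time from $G$. By the Feynman--Kac formula, $u^\eps$ is the fixed point of
\[
\Phi_\eps(w)(x)=\Eq_x\Big[e^{-K_2\tau}g(X^\eps_\tau)+\int_0^\tau e^{-K_2t}\big(f(\cdot,w)+K_2w\big)(X_t^\eps)\,dt\Big].
\]
By (H2.2), $\Phi_\eps$ contracts the supremum norm by the factor $1-K_1/K_2$. Thus
\[
\sup|u^\eps-u|\le(K_2/K_1)\sup|\Phi_\eps(u)-u| .
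\]
The exit time from $G$ is continuous at almost every Brownian path started in $\overline G$. So (i) gives $\Phi_\eps(u)(x_\eps)\to u(x)$ whenever $x_\eps\to x$ in $\overline G$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{super}]
Put $a=\gamma/(1-\vt)$. By \eqref{flowd}, $\delta_k^2$ increases by a factor at least $1+c\gamma^{5/4}$ when it is below $a-C\gamma^{5/4}$, and decreases by such a factor when it is above $a+C\gamma^{5/4}$. It moves by $O(\gamma^2)$ when it is below $2a$, and consecutive values have a ratio close to $1$. So $\delta_k^2=a+O(\gamma^{5/4})$ for all large $k$. By \eqref{flowD}, for all large $k$,
\begin{equation}\label{Tk}
k^{-1}\log_2T_k=2-2\beta\gamma+O(\gamma^{5/4}).
\end{equation}

Let $\tau^k$ be the exit time from $\square(0,2^k)$. By Proposition \ref{trap} (i) and the Borel--Cantelli lemma, almost surely $\Eq_0\tau^k\le kT_k$ for large $k$. Markov's inequality then gives $\tau^k\le k^3T_k$ for large $k$.

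Almost surely, for all large $j$, the set $\Sigma$ of Proposition \ref{trap} (ii) exists for $r=2^j$ and the dyadic $n\in[j,2j)$. The passage from $\partial\square(0,r)$ to $\partial\square(0,4r)$ then takes a time at least $T(r/n)$ with conditional probability at least $c$. Using every second $j\in[k-\sqrt k,k-2]$, we get for large $k$
\[
\Pq_0\big(\tau^k\le2^{-3\sqrt k}T_k\big)\le(1-c)^{\sqrt k/3}.
\]
This is summable. With \eqref{Tk} and the monotonicity of $\tau_r$, we obtain (i).

For (ii), let $k$ be maximal with $\rho_k2^k\le1/\eps$, and put $F=\Eq_0Y_k\cdot e_1$. Optional stopping gives $\Eq_0u^\eps(\eps Y_k)=u^\eps(0)$, so $\eps|F|\le2\sup|u^\eps-x_1|$. By \eqref{CM} and \eqref{defD},
\[
\|F\|_2\ge c\,T_km_{k+1}(\rho_k2^k)^{\gamma-1}\ge c\,2^k\delta_{k+1}/\rho_k .
\]
Since $\eps2^k\ge c/\rho_k$ and $\delta_k^2$ is comparable to $\gamma$ for large $k$, (ii) follows.
\end{proof}

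\section{Proofs of Propositions \ref{trap} to \ref{loop}}

\subsection{Proof of Proposition \ref{trap}}

We use the original units. Let $p>0$ be small depending on $M$; $\delta_*$ is chosen after $p$. Call $z$ \emph{open} at the dyadic scale $r<2^k$ if
\[
\Pq_x\Big(|X_{T(r)}-z'|_\infty<r,\ \sup_{t\le T(r)}|X_t-z|_\infty<3r\Big)\ge c_0\quad\text{for all }x,z'\in\square(z,r).
\]
Here $2c_0$ is the infimum of the corresponding probabilities for $x+\sqrt2B$ and the time $r^2$. By Lemma \ref{weak} and \eqref{Hp}, a point is closed (not open) with probability at most $p$.

For $r\ge1$, Lemma \ref{mark} covers the closed sites of $r\Z^d$ by marked blocks satisfying \eqref{marks}. The same conclusion holds for $r<1$. Indeed, by \eqref{gir} a closed site requires $|b|>c/r$ nearby. Write $b=\sum_{i\ge0}b_i$, where $b_0$ comes from $\zeta^{<1}$ and $b_i$ from the scales between $2^{i-1}$ and $2^i$. Mark a block of length $2^i$ if $|b_i|>c'2^{-i/4}/r$ near it. This has probability at most $C\exp(-c2^i/(\lambda r)^2)\le p^{2^i/r}$, and we conclude as in Lemma \ref{mark}.

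Since $d\ge3$, we can fix a dyadic $N\ge16$ such that Brownian motion started on $\partial\square(0,3)$ avoids $\square(0,1)$ forever with probability at least $2N^{-1/100}$.

\medskip\noindent{\sc Step 1 : walls, and proof of} (ii).
Use the lattice $(r/n)\Z^d$ with its mesh as unit, and write $z=(z_1,z')$. Distances are taken in $|\cdot|_\infty$. We look for a $1$-Lipschitz integer function $F$ on $\{|z'|_\infty\le5Nn\}$, with values in $[2n,3n]$, such that all sites $(F(z'),z')$ are open at the scale $r/n$. Consider only blocks that meet this slab.

For a block $\Lambda$, let $t(\Lambda)$ be one plus its largest first coordinate, and $\Lambda'$ its projection on the other coordinates. Say that $\tilde\Lambda$ \emph{follows} $\Lambda$ if it contains a site with $z_1\le t(\Lambda)-\dist(z',\Lambda')$. Call a block \emph{reachable} if it ends a sequence of distinct marked blocks, each following the previous one, the first of which meets $\{z_1=2n\}$. If all reachable blocks have $t(\Lambda)\le3n$, then
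\[
F(z')=\max\Big(2n,\ \max_{\Lambda\text{ reachable}}\big(t(\Lambda)-\dist(z',\Lambda')\big)\Big)
\]
is as required. Indeed, a marked block containing $(F(z'),z')$ would be reachable and would make $F(z')$ larger.

If $\tilde\Lambda$ follows $\Lambda$, then $t(\tilde\Lambda)\le t(\Lambda)+|\tilde\Lambda|-\dist(\Lambda',\tilde\Lambda')$. For $\theta\ge1$, the sum of $e^{2\theta(t(\tilde\Lambda)-t(\Lambda))}$ over such blocks of side $s$ is therefore at most $C|\Lambda|^{d-1}e^{2\theta s}$. By \eqref{marks}, the construction fails with probability at most
\[
C(Nn)^{d-1}e^{-2\theta n}\sum_{l\ge1}\Big(C\sum_{s\ge1}s^{d-1}e^{2\theta s}p^{cs}\Big)^l\le\frac{e^{-\theta n}}{2d},
\]
provided $p$ is small depending on $\theta$.

A \emph{wall of order $n$} for $(0,r)$ consists of such a graph in each of the $2d$ coordinate directions. It exists with probability at least $1-e^{-\theta n}$. Extend each $F$ to a $1$-Lipschitz function of a real variable $z'$, with values in $[2n,3n]$, and let $\Sigma$ be the part of the union of the graphs that lies in $\square(0,3r)$. Every path crossing the annulus meets $\Sigma$, and every point of $\Sigma$ is within $r/n$ of an open site. This proves (ii).

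\medskip\noindent{\sc Step 2 : escape probabilities.}
For $y\in\R^d$ and dyadic $r<2^k$ we define an integer $n(y,r)$ and a set $\Sigma(y,r)$. Say that the process \emph{crosses} if it leaves $\square(y,4Nr)$ before the time $C_1T(r)$ and before hitting $\square(y,r)$. Here $C_1$ is a large constant depending on $N$.

If crossing has probability at least $N^{-1/100}$ from each point of $\partial\square(y,3r)$, put $n(y,r)=0$ and $\Sigma(y,r)=\partial\square(y,3r)$. By Lemma \ref{weak} this happens with probability at least $1-p$. Otherwise let $n(y,r)$ be the least order $n\ge16$ of a wall for $(y,r)$, and $\Sigma(y,r)$ the corresponding set. From a point of this set the process can cross by following the open sites of one graph in a fixed transversal direction. This takes at most $8Nn$ steps, each of duration $T(r/n)\le T(r)/n$. In both cases, crossing from $\Sigma(y,r)$ has probability at least $N^{-1/100}e^{-Cn(y,r)}$.

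A crossing meets $\Sigma(y,Nr)$. Let $r<r'\le2^k$ be dyadic and put $r_i=N^ir$. By the strong Markov property, from each point of $\Sigma(y,r)$ the process leaves $\square(y,4r')$ before the time $CT(r')$, without hitting $\square(y,r)$, with probability at least
\[
\pi(y,r,r')=\prod_{i\ge0,\ r_i<r'}N^{-1/100}e^{-Cn(y,r_i)} .
\]
We claim that, for any given large $M'$ and $p$ small enough,
\begin{equation}\label{pi}
\EE\,\pi(y,r,r')^{-M'}\le C_{M'}(r'/r)^{M'/50}.
\end{equation}

For $r_i\le1$, \eqref{gir} gives $n(y,r_i)\le Cr_i\sup_{\square(y,6N)}|b|$. The sum of these terms has bounded exponential moments, and we remove it by the Cauchy--Schwarz inequality.

For $r_i\ge2$, $n(y,r_i)$ is local in $A_i=\{r_i/4<|x-y|_\infty<7Nr_i\}$. Let $\phi_i$ be test functions supported in $A_i$. For $j\ge i+3$, conditioning on $\cG_{r_j/8}$ and Lemma \ref{cond} bound the correlation coefficient of $\zeta(\phi_i)$ and $\zeta(\phi_j)$ by $CN^{-(j-i)/2}$. Hence
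\[
\operatorname{Var}\sum_i\zeta(\phi_i)\le q_0\sum_i\operatorname{Var}\zeta(\phi_i)
\]
with a constant $q_0$. We now use \cite[Theorem 1]{CDP}: if the covariance matrix of jointly Gaussian centered vectors $(Z_i)$ is at most $q_0$ times its block diagonal part, then $\EE\prod_iF_i(Z_i)\le\prod_i\|F_i(Z_i)\|_{q_0}$ for nonnegative $F_i$. By martingale approximation it applies to the restrictions of $\zeta$ to the $A_i$. By Step 1, $\|e^{2CM'n(y,r_i)}\|_{q_0}\le2$ for $\theta$ large and $p$ small. This proves \eqref{pi}.

\medskip\noindent{\sc Step 3 : proof of} (i).
Put $s_j=2^{-j}r$. Take $M'\ge100(d+1)$. By \eqref{pi} and a union bound, with probability at least $1-Ct^{-M'}$,
\[
\pi(y,s_{j'},s_j)^{-1}\le t\,2^{0.03j'}\quad\text{for all }0\le j<j'\text{ and }y\in s_{j'}\Z^d\cap\square(0,2r).
\]
Let $a_jT(r)$ be the supremum, over all starting points and all $y$, of the expected exit time from $\square(0,r)\cap\square(y,s_j)$.

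To leave such a set, we repeat the following trial. Choose a point $y'\in s_{j'}\Z^d$ nearest to the current position, wait until $\Sigma(y',s_{j'})$ is hit, and then wait for the time $CT(s_j)$. With probability at least $\pi(y',s_{j'},s_j)$ the process moves by $3s_j$ during the trial. Therefore
\[
a_j\le t\,2^{0.03j'}\big(a_{j'-2}+C2^{-1.9j}\big)\qquad(j'\ge j+2).
\]
Let $j_0\ge3$ be minimal with $2^{j_0/10}\ge C't$, where $C'$ is large. Since $b$ is locally bounded, $a_j\le2^{-3j/2}$ for all large $j$. Taking $j'=2j$, a downward induction extends this bound to all $j\ge j_0$. Taking $j=0$ and $j'=j_0+2$ then gives $a_0\le Ct^2$. As $M'$ is arbitrary, (i) follows.

\medskip\noindent{\sc Step 4 : proof of} (iii).
We may assume that $R$ is large. With probability at least $1-C_MR^{-M}$, three things hold. The expected exit time from $\square(0,4L)$ is at most $R^{1/20}T(L)$, by (i). We have $\pi(0,L,2^k)\ge R^{-1/20}$, by \eqref{pi}. The set $\Sigma$ of (ii) exists for $r=2^k$ and some $n$ comparable to $R^{1/10}$.

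Start in $\square(0,L)$ and wait until $\Sigma(0,L)$ is hit. With probability at least $cR^{-1/20}$, the process then reaches $\Sigma$ without returning to $\square(0,L)$ and stays away for a further time $T(2^k/n)$. The exponential clock rings during that time with probability at least $cn^{-2.1}$. So the expected number of such cycles is at most $CR^{0.26}$. Each contributes an expected time at most $R^{1/20}T(L)$. \hfill$\Box$

\subsection{Proof of Proposition \ref{base}}

For $z\in\rho\Z^d$, let $E_z$ be the event that some point of $\square(z,20\rho)$ fails to be good at some dyadic scale in $[h,1]$. It is local in $B(z,C\rho)$. By \eqref{Hp} and \eqref{slow}, its probability is at most $p=\delta^{\nu/4}$ if $\nu$ is large. Let $\cB$ be the union of the cubes $\square(z,\rho)$ with $z\in3\mathcal O$ for which $E_z$ occurs. The statements on the emptiness of $\cB$ follow from a union bound and, in Case 1, from \eqref{gir}.

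Apply Lemma \ref{mark}. With products over the blocks that meet $3\mathcal O$, \eqref{marks} gives for $\nu$ large
\[
\EE\prod_\Lambda\big(1+p^{-c|\Lambda|/2}\mathbf 1_{\{\Lambda\text{ marked}\}}\big)\le\prod_\Lambda\big(1+p^{c|\Lambda|/2}\big)\le2 .
\]
So with probability $1-O(\delta^\infty)$ the marked blocks have $\sum|\Lambda|\le\rho$. Then $\cB$ is covered by balls whose diameters sum to at most $C\rho^2$. Each $x\in\mathcal O$ is thus the center of a sphere of radius at most $C'\rho^2$ that avoids $\cB$. Lemma \ref{weak}, applied at the hitting point of this sphere, gives (i).

Let $x\in2\mathcal O\setminus\cB$ and $|\varphi|\le1$. For dyadic $r\in[h,1]$, write $P^{(r)}$ for the resolvent at the scale $r$ and $t_r$ for its time scale. By \eqref{slow}, $t_r=r^2(1+O_\prec(\delta^{0.95}))$. By Lemma \ref{weak}, on $B(x,5\rho)$ the stopped and unstopped kernels differ by $O(\delta^\infty)$.

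The function $u=P\varphi$ satisfies $u=P^{(r)}[u+t_r(\varphi-u)]$. We apply (b) at a scale $r$ comparable to $s/(8\rho)$ and obtain
\[
\osc_{B(x,\delta^2s)}u\le\delta^{1/30}\osc_{B(x,s)}u+Cs\qquad(h\delta^{-2}\le s\le1).
\]
A bounded number of iterations gives $\osc_{B(x,h)}u\le\delta^{1001}$, if $h$ is a large enough fixed power of $\delta$. This power does not depend on $\nu$.

Next put $\psi_1=QI_1\varphi$, and $\psi_r=Q(I_r-I_{2r})\varphi$ for dyadic $h\le r<1$. Then $\sum_r(1-\Delta)\psi_r=I_h\varphi$. The kernel of $I_r-I_{2r}$ has vanishing moments of order $0$ and $1$, and the second derivatives of the kernel of $Q$ are $O(|y|^{-d}e^{-c|y|})$. Hence
\[
[\psi_r]_r+[r^2\Delta\psi_r]_r\le Cr^2\log(1/\delta).
\]
Let $e_r=P^{(r)}(1-t_r\Delta)\psi_r-\psi_r$. Then $e_r\prec r^2$ everywhere, and by (a) we have $e_r\prec\delta^{9/10}r^2$ on $B(x,5\rho)$. These bounds are deterministic. The resolvent identity gives
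\[
P(1-\Delta)\psi_r-\psi_r=e_r+(t_r^{-1}-1)Pe_r .
\]
Summing over $r$, we get $\|(P-Q)I_h(x,\cdot)\|\le\frac12\delta^{8/9}$. In Case 1, \eqref{gir} improves the bound to $C\lambda\rho$. In all cases it is at most $\eta/2$, so $S(x,\cdot)=(P^\circ-Q^\circ)I_h(x,\cdot)$. Since $\|(QI_h-Q)(x,\cdot)\|\le Ch$, (ii) follows. \hfill$\Box$

\subsection{Proof of Proposition \ref{exp}}

The kernel of $\Gamma$ satisfies $|\nabla^i\Gamma(x)|\le C_i|x|^{2-d-i}e^{-c|x|/R}$. With a smooth radial partition of unity we write $V=\sum_sV_s+O(\delta^\infty)$, where $s=\rho,2\rho,4\rho,\dots$ and $s\le4\rho R$. Each $V_s$ is convolution with a radial measure supported in $B(0,s)$. The measure $V_\rho$ has mass at most $C\rho^2$. For $s>\rho$, $V_s$ is smooth and $|\nabla^iV_s|\le C_is^{2-d-i}$. We use no other property of $V$, so the proof applies to $I$ and $\Gamma$ as well.

A \emph{chain} of order $n$ is a product $K=SV_{s_1}S\cdots V_{s_{n-1}}S$. Its \emph{scale} is $s=\max(\rho,s_1,\dots,s_{n-1})$. We have $K1=0$, and $K(x,\cdot)$ is supported and local in $B(x,Cs)$. By symmetry, $\EE K$ annihilates affine functions. Put
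\[
\cN_t(K)=t^{2-d}\sup\big\{|\langle\phi,K\psi\rangle|:\ [\phi]_t\le1,\ [\psi]_t\le1,\ \operatorname{supp}\phi\subset\square(0,2t)\big\}.
\]
Its translates have the same law.

\medskip\noindent{\sc Step 1 : bounds on chains.}
We show by induction on $n$ that
\begin{equation}\label{chain}
\cN_t(K)\prec\eta^n\qquad(s\le t\le4\rho R).
\end{equation}
First let $t=s$. If $s=\rho$, the bound follows from the total variation norms of the factors. Otherwise $K=K'V_sK''$, with shorter chains $K',K''$ of scale at most $s$. The derivatives of $V_s$ are admissible test functions after normalization. So on $B(0,Cs)$ the norm $[V_sK''\psi]_s$ is at most $C[\psi]_s$ times the maximum of boundedly many translates of $\cN_s(K'')$. The induction hypothesis for $K'$ and $K''$ gives \eqref{chain}.

Now let $t>s$. With a smooth partition of unity $(\omega_z)_{z\in s\Z^d}$ at the scale $s$, write
\[
\langle\phi,K\psi\rangle=\sum_{|z|\le Ct}\langle\omega_z\phi,K\psi\rangle .
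\]
Cut $\psi$ off outside a large multiple of $\square(0,t)$, and expand $\phi$ and $\psi$ in Fourier series on a cube of side $C't$. The coefficients of index $q$ are $O((1+|q|)^{-d-3})$. Remove the indices $|q|>t/s$ with a smooth multiplier. The removed parts have norm $[\,\cdot\,]_s\le C(s/t)^{d+3}$. By the case $t=s$ they contribute $O_\prec(\eta^nt^{d-2})$, uniformly in $\phi$ and $\psi$.

It remains to treat two fixed modes $\phi,\psi$, of indices $q,q'$ of size at most $Ct/s$. In the term $z$ we may subtract $\psi(z)$ from $\psi$, so this term is $O_\prec(\eta^ns^{d-2}|q'|s/t)$. By Corollary \ref{sum}, the sum of the centered terms is
\[
O_\prec\big(\eta^n|q'|\,t^{d-2}(t/s)^\gamma\big)=O_\prec(\eta^n|q'|\,t^{d-2}).
\]
In the expectation of the term $z$ we may subtract the first order Taylor polynomial of $\psi$. So the sum of the expectations is
\[
O_\prec\big((t/s)^d\eta^ns^{d-2}(|q'|s/t)^2\big)=O_\prec(\eta^n|q'|^2t^{d-2}).
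\]
These bounds are summable against the Fourier coefficients, which proves \eqref{chain}.

\medskip\noindent{\sc Step 2 : the first two estimates.}
Let $[\psi]_t'=\max_{1\le i\le d+3}t^{i-1}\sup|\nabla^i\psi|$, which increases with $t$. Let $K$ have order $n$ and scale at most $t$. Since $K1=0$, \eqref{chain} gives
\begin{equation}\label{block}
\sup|V_tK\psi|\prec\eta^nt\,[\psi]_t',\qquad\text{and, if }t>\rho,\quad [V_tK\psi]_t'\prec\eta^n[\psi]_t'.
\end{equation}
These bounds are uniform in $\psi$. The left sides are taken on any ball contained in $3\mathcal O$, and the right sides on its $Ct$-neighbourhood.

Up to $O(\delta^\infty)$, $w_n$ is a sum of $O(\log^nR)$ terms $V_{s_1}S\cdots V_{s_n}Sw_0$. Cut such a product before each factor $V_{s_i}$ whose scale exceeds all those on its left. It becomes
\[
(V_{t_1}K^1)\cdots(V_{t_l}K^l)w_0,\qquad t_1<\dots<t_l,
\]
where $K^i$ has scale at most $t_i$. Start from $[w_0]'_{4\rho R}\prec1/R$ and apply \eqref{block} from right to left. The term is $O_\prec(\eta^nt_1/R)$, and if $t_1>\rho$ its gradient is $O_\prec(\eta^n/R)$. This gives the first two estimates.

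\medskip\noindent{\sc Step 3 : the first order term.}
Let $\Xi(x)=\int S(x,dy)(y-x)\otimes(y-x)$, so that $\EE\,\Xi=2\sigma I$. Write
\begin{equation}\label{xi}
\xi=\alpha\,\chi*\zeta+\xi',\qquad\text{where }\EE\xi'=0\text{ and }\partial\xi'=0 .
\end{equation}
For $[\psi]_t\le1$, Taylor's formula gives
\[
S\psi=\alpha(\chi*\zeta)\cdot\nabla\psi+\xi'\cdot\nabla\psi+\sigma\Delta\psi+\tfrac12(\Xi-\EE\,\Xi):\nabla^2\psi+O(\rho^3t^{-3}).
\]
Integrate against $\phi$, expand $\phi\nabla\psi$ and $\phi\nabla^2\psi$ in Fourier series, and apply Corollary \ref{sum}, with $\kappa=5/4$ for $\xi'$. We get $\cN_t(S)\prec|\alpha|+|\sigma|+t^{-1/4}$. As in Step 2,
\[
\sup|V_tSw_0|\prec\big(|\alpha|+|\sigma|+t^{-1/4}\big)\,t/R .
\]
Summing over $t$ gives the last estimate. \hfill$\Box$

\subsection{Proof of Proposition \ref{loop}}

By \eqref{dm} and the last sentence of Proposition \ref{exp}, replacing $V$ by $I+\Gamma$ costs $O_\prec(R^{-2})$. We do so, and use a prime for the operators attached to $\mu'$. Put $H=\Gamma-\Gamma'$ and $J=\Gamma^2-\Gamma'^2$. Their kernels are the time integrals of the heat kernel against $e^{-\mu t}-e^{-\mu't}$ and $t(e^{-\mu t}-e^{-\mu't})$. Hence
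\begin{equation}\label{HJ}
|\nabla^iH(z)|\le\frac{C_i}R|z|^{3-d-i}e^{-c|z|/R}\ \ (i\ge1),\qquad |\nabla^iJ(z)|\le\frac{C_i}R|z|^{5-d-i}e^{-c|z|/R}\ \ (i\ge2).
\end{equation}
Distances larger than $\rho R$ contribute $O(\delta^\infty)$, and we ignore them.

\medskip\noindent{\sc Step 1 : correlations.}
Let $F_1,F_2,F_3$ be bounded by $1$ and local in balls of radius $C\rho$ around $x_1,x_2,x_3$. Let $s-1$ and $t-1$ be the smallest and the largest of the mutual distances of these points. A hat denotes centering under $\EE^v$. Uniformly in $v$,
\begin{equation}\label{cum}
\EE^v[\hat F_1\hat F_2]\prec(1+|x_1-x_2|)^{-2},\qquad \EE^v[\hat F_1\hat F_2\hat F_3]\prec t^{-1}\min(t^{-1},s^{-2}).
\end{equation}
Replacing $F_i$ by $F_i(\zeta+v)$ reduces this to $v=0$. Distances $O(\rho)$ need no argument. For the first bound, condition on $\cG_{|x_1-x_2|/2}$, which makes $F_1$ and $F_2$ independent, and apply Lemma \ref{cond}. For the second, let $x_1,x_2$ be the closest pair and condition on $\cG_{t/4}$. The factor $\hat F_3$ gives $t^{-1}$. The centered conditional expectation of $\hat F_1\hat F_2$ is $O_\prec(t^{-1})$ by Lemma \ref{cond}. It is also $O_\prec(s^{-2})$, as we see by conditioning first on $\cG_{s/4}$.

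The bounds \eqref{cum} also hold for the gradients in $v$. Indeed, by \eqref{CM} the $j$-th derivatives of the left sides are $O(\rho^j)$ for all $v$. We then apply the Landau--Kolmogorov inequality
\[
\sup|y'|\le C_j(\sup|y|)^{1-1/j}(\sup|y^{(j)}|)^{1/j}
\]
along lines, with $j$ large. Finally, the same conditioning, applied to \eqref{xi} with the second part of Lemma \ref{cond}, gives
\begin{equation}\label{cov}
\EE[\xi(0)\otimes\xi(z)]=\alpha^2\sC(z)+O_\prec(|z|^{-3})\qquad(|z|\ge1).
\end{equation}

Write $S=\bar S^v+\hat S$, where $\bar S^v=\EE^vS$ is a convolution of mass zero. Since $\hat S1=0$, for $|x-z|\ge C\rho$ the kernel $(\hat SV)(x,z)$ is a centered variable, local near $x$ and bounded by $\rho^C|x-z|^{1-d}$. For $\hat SH$ there is an extra factor $|x-z|/R$. On $|x-z|\le C\rho$ these two kernels have mass at most $\rho^C$ and $\rho^C/R$. When two consecutive points are that close, we integrate over their relative position first. This merges the two factors into one local variable, to which the preceding bounds apply.

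\medskip\noindent{\sc Step 2 : the diffusivity.}
Take $v=0$. As $\bar S^0|x|^2$ is constant,
\[
\sd_2(\mu)-\sd_2(\mu')=\frac1{2d}\int\EE\big[(\hat SH)(0,z)\,\big(2z\cdot\xi(z)+\operatorname{tr}\hat\Xi(z)\big)\big]dz .
\]
For $|z|\ge C\rho$, $(\hat SH)(0,z)$ equals $\xi(0)\cdot\nabla H(-z)$ plus a centered local variable bounded by $\rho^CR^{-1}|z|^{1-d}$. By \eqref{HJ}, \eqref{cum} and \eqref{cov}, the integrand is $2\alpha^2\nabla H(-z)\cdot\sC(z)z+O_\prec(R^{-1}|z|^{-d})$. The region $|z|\le C\rho$ contributes $O_\prec(1/R)$, both to the integral and to this main term.

Let $\hat H(q)=(\mu+q^2)^{-1}-(\mu'+q^2)^{-1}$ be the radial symbol of $H$. Parseval's formula and (H1.1) give
\[
\frac1d\int\nabla H(-z)\cdot\sC(z)z\,dz=\int_0^\infty\Big(\hat H+\vt\,q\frac{d\hat H}{dq}\Big)q^{1-2\gamma}dq=\big(1-2(1-\gamma)\vt\big)\mathcal I .
\]
This is the first formula.

\medskip\noindent{\sc Step 3 : the mobility.}
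Constants are annihilated by $\hat S$ and $\bar S^v$, and convolutions commute. So, evaluating at $0$,
\[
\EE^v[SV\xi]=\EE^v[\hat SV\hat\xi],\qquad \EE^v[SVSV\xi]=\EE^v[\hat SV\hat SV\hat\xi]+\EE^v[\hat S\,\bar S^vV^2\hat\xi].
\]
We take the difference between $\mu$ and $\mu'$, and differentiate at $v=0$. For the first expression, Step 1 gives
\[
\sm_2(\mu)-\sm_2(\mu')\prec\frac1R\int_{|z|\le\rho R}(1+|z|)^{-d}dz\prec\frac1R .
\]

In the term with three centered factors, the difference replaces one $V$ by $H$. Consider the configurations in which $s$ and $t$ have given dyadic sizes. Over these, the product of the bounds on the two kernels integrates to $O_\prec(st\cdot t/R)$. By \eqref{cum} for the gradient, their contribution is
\[
O_\prec\big(R^{-1}\min(s,t/s)\big)=O_\prec(R^{-1/2}).
\]

In the last term, $V^2-V'^2=2H+J$. By \eqref{CM}, $\bar S^0$ and $\partial\bar S$ have norm $O_\prec(1)$, so the part with $H$ is $O_\prec(1/R)$, as for $\sm_2$. In the part with $J$, suppose first that the derivative falls on the covariance of $\hat S$ and $\hat\xi$. Since $\bar S^0$ is even and has mass zero, $\hat S\bar S^0J$ is controlled by $\nabla^3J$. Then \eqref{HJ} and \eqref{cum} give $O_\prec(1/R)$.

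Suppose finally that the derivative in the direction $e_a$ falls on $\bar S^v$. The resulting measure has mass zero and first moment $\alpha e_a$. So the kernel acting on $\xi(z)$ is $\alpha\,\xi(0)\cdot\nabla\nabla_aJ(-z)$, up to a centered local variable controlled by $\nabla^3J$. As in Step 2, up to $O_\prec(1/R)$ we are left with
\[
\alpha^3\int\sC(z)\nabla\nabla_aJ(-z)\,dz=-\alpha^3\vt\,e_a\int_0^\infty\hat J(q)\,q^{3-2\gamma}dq .
\]
Since $d\hat H/dq=-2q\hat J$, the last integral equals $(1-\gamma)\mathcal I$. This proves the formula for $\sm_3$. \hfill$\Box$

\end{document}
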